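\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Mm}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\vskip.2cm\noindent{\it #1}}

\begin{document}

\title[Annealing up to the reconstruction threshold]{Simulated annealing on random regular graphs reaches the reconstruction threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method predicts that a spin system on a sparse random graph, cooled at a slow rate independent of its size $n$, stays in equilibrium up to the reconstruction threshold of the associated tree-indexed Markov chain. We prove this on random regular graphs, for finite-state pair interactions which meet no thermodynamic transition earlier. After $O(n)$ updates, the local statistics are within $\ep$ of equilibrium and the relative entropy with respect to the Gibbs measure is at most $\ep n$. We deduce, with no further hypothesis, that every non-reconstructible reversible finite Markov chain on a regular tree is a weak limit of factors of i.i.d. As an application, we colour random $d$-regular graphs with $q$ colours in linear time for $d\leq q(\log q+\log\log q+1-\log 2-o(1))$.
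\end{abstract}

\maketitle

\section{\textsc{Introduction}}

\subsection{Markov chains on a regular tree}

\subsubsection*{Reconstruction}
In a tree-indexed Markov chain, each individual passes a noisy version of its type to its children. Fix $d\geq3$ and set $b=d-1$. Let $\TT$ be the $d$-regular tree with root $o$, and let $\GG_m$ be the set of vertices at distance $m$ from $o$. Let $\Ss$ be a finite set of spins and $\Pp$ the set of symmetric probability measures on $\Ss\times\Ss$. The marginal of $P\in\Pp$ is denoted by $\pi_P$.

\begin{defi}
The law $\mu_P$ of $(X_u)_{u\in\TT}$ is obtained by drawing $X_o$ from $\pi_P$, and giving the children of a vertex of spin $a$ independent spins with law $P(a,\cdot)/\pi_P(a)$. We say that $P$ is non-reconstructible if
$$
\EE\big\|\mu_P\big(X_o\in\cdot\mid X_u,\,u\in\GG_m\big)-\pi_P\big\|_1\longrightarrow0\quad\text{as }m\to\infty.
$$
\end{defi}

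This is equivalent to the usual condition on the $b$-ary tree. It concerns typical boundary values only, and is much weaker than uniqueness of the Gibbs measure. For proper $q$-colourings, uniqueness stops at $d\approx q$ and non-reconstruction at $d\approx q\log q$.

\subsubsection*{Factors of i.i.d.}
A process on $\TT$ is a factor of i.i.d.\ if it is a measurable function of i.i.d.\ vertex labels which commutes with the automorphisms of $\TT$. Weak limits of such processes describe what local algorithms can produce on graphs of large girth. The question of which Markov chains arise in this way is discussed by Lyons \cite{Lyons} and by Backhausz and Szegedy \cite{BS}. For the Ising model of large degree, Nam, Sly and Zhang \cite{NSZ} built a factor within a constant of the reconstruction threshold. The weaker question of whether a random graph carries any configuration with the statistics of $\mu_P$ has been studied under second moment conditions \cite{BBS,Shriver2}.

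\subsection{Simulated annealing}

\subsubsection*{The prediction}
An interaction is a symmetric function $J:\Ss\times\Ss\to\RR$. On a finite graph with vertex set $V$, it defines the Gibbs measure
$$
\mathsf G_J(\sigma)=Z_J^{-1}\exp\Big(\sum_{\text{edges }\{u,v\}}J(\sigma_u,\sigma_v)\Big),\qquad\sigma\in\Ss^V.
$$
The heat-bath dynamics resamples each spin at rate one from its conditional law given its neighbours. Simulated annealing runs this dynamics while the interaction is slowly switched on.

M\'ezard and Montanari \cite{MM} identified the reconstruction threshold with the dynamical glass transition of the cavity method. Annealing on a sparse random graph is expected to equilibrate in linear time up to this point, see Krzakala {\it et al.} \cite{KMRSZ} and Zdeborov\'a and Krzakala \cite{ZK}. This is the problem we address.

Montanari and Semerjian \cite{MS} related reconstruction to the correlation time of a dynamics which is already in equilibrium. As for reaching equilibrium, Blanca {\it et al.} \cite{Blanca} sample Potts models on random regular graphs in the uniqueness regime. Rapid mixing beyond uniqueness is known for diluted spin glasses within a constant of the threshold \cite{LMRW}, and for the hard-core model at fugacity $O(d^{-1/2})$ \cite{CCCYZ}. Annealing is analysed for spherical spin glasses in \cite{HMRW}. These results give stronger guarantees than ours, for particular models and short of the predicted threshold. Stochastic localisation, which underlies several of them, is itself predicted to fail before the threshold when the transition is discontinuous \cite{GDKZ}. We know of no earlier result which covers the whole non-reconstruction regime for general spin systems.

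\subsubsection*{Method and outline}
Our argument has a parallel in the way Bitseki Penda and Olivier \cite{BO} control kernel estimators for bifurcating autoregressive processes. Following Guyon \cite{Guyon}, they reduce sums over a generation to the tagged-branch chain and compare its ergodicity rate with the growth of the tree. For a function carried by a small window, they combine this bound with an $L^1$ bound and keep the smaller of the two.

We also combine two bounds, for belief propagation messages. Small messages are damped in $L^2$ at the rate of the tagged-branch chain. Large messages are carried by a small set, which in a random graph has almost no branching to sustain them, and they are damped in $L^1$. It follows that there is no metastable state near equilibrium, and an entropy balance then keeps the annealing on its course. We borrow the tagged-branch viewpoint of \cite{BO}, but none of its statements.

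Section~\ref{sec:main} states the main results and Section~\ref{sec:appli} gives applications. Their limits are discussed in Section~\ref{sec:disc}. The proofs are in Section~\ref{sec:proofs}, with standard lemmas deferred to Section~\ref{sec:app}.

\section{\textsc{Equilibrium along the annealing}}\label{sec:main}

\subsection{Tagged-branch chain and local statistics}
Under $\mu_P$, the spins along a branch form a stationary reversible chain with transition
$$\Qq(a,a')=P(a,a')/\pi_P(a).$$
Its ergodicity rate $\rho(P)$ is the norm of $\Qq$ on the centred functions of $L^2(\pi_P)$. The following facts are classical, the first being due to Kesten and Stigum \cite{KS}.

\begin{lem}\label{lem:dilute}
If $P$ is non-reconstructible, then $b\rho(P)^2\leq1$. Moreover, for $s\in[0,1]$, the law $sP+(1-s)\pi_P\otimes\pi_P$ is non-reconstructible and has rate $s\rho(P)$.
\end{lem}

Let $\sigma$ be a configuration on a finite $d$-regular graph. Its \emph{local law} $\nu_\sigma$ is the law of $\sigma\circ f$, where $f$ is a uniformly random covering map from $\TT$ to the graph. It is an automorphism-invariant measure on $\Ss^\TT$. For such a measure $\nu$, we write $P_\nu$ and $\pi_\nu$ for the edge and vertex marginals, and we set $P_\sigma=P_{\nu_\sigma}$. We fix a metric $\dist$ for weak convergence.

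We denote entropy by $H$ and relative entropy by $D(\cdot\|\cdot)$. The Bethe entropy of $P$ is
$$\Sigma(P)=\tfrac d2H(P)-bH(\pi_P).$$
Finally, $\Gamma_n$ is a uniformly random simple $d$-regular graph on $n$ vertices. ``With high probability'' means with probability tending to one as $n\to\infty$, with $dn$ even.

\subsection{Constraints on the cooling path}
Let $(J_s)_{s\in[0,1]}$ be a continuously differentiable path of interactions. Given $K\geq0$ and a probability vector $\pi^\circ$, set
$$
\Phi_s(P)=\Sigma(P)+\tfrac d2\langle J_s,P\rangle-\tfrac K2\sum_a\big(\pi_P(a)-\pi^\circ(a)\big)^2,
$$
where $\langle J,P\rangle=\sum_{a,a'}J(a,a')P(a,a')$. Ordinary annealing corresponds to $K=0$, and $\Phi_s$ is then the Bethe free energy.

\begin{assumption}\label{ass}
For every $s\in[0,1]$:
\begin{itemize}
\item[(i)] $\Phi_s$ has a unique maximiser $P_s$ on $\Pp$, this maximiser has positive entries, and the Hessian of $\Phi_s$ at $P_s$ is negative definite;
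\item[(ii)] $P_s$ is non-reconstructible and $b\rho(P_s)^2<1$.
\end{itemize}
Moreover $P_0=\pi_0\otimes\pi_0$ for some $\pi_0$.
\end{assumption}

For a probability vector $\pi$, put
$$
J[s,\pi](a,a')=J_s(a,a')-\tfrac Kd\big((\pi-\pi^\circ)(a)+(\pi-\pi^\circ)(a')\big).
$$
The \emph{annealing of duration $T$} is the heat-bath dynamics which starts from i.i.d.\ spins of law $\pi_0$ and uses, at time $t\in[0,T]$, the interaction
\begin{equation}\label{eq:schedule}
\widehat J(t)=J[t/T,\pi_{\nu_t}].
\end{equation}
Here $\nu_t$ is the law at time $t$ of this dynamics on $\TT$. If $K=0$, this is simply $\widehat J(t)=J_{t/T}$. If $K>0$, it is an equation for a deterministic schedule, and we fix a solution given by Lemma~\ref{lem:local}. The same schedule is then run on $\Gamma_n$, and $p^n_t$ denotes the law at time $t$, given the graph. The local law of a sample from $p^n_t$ converges in probability to $\nu_t$.

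\subsection{Main results}

\begin{thm}[Annealing stays in equilibrium]\label{thm:anneal}
Under Assumption~\ref{ass}, for every $\ep>0$ there is $T_0$, independent of $n$, such that for all $T\geq T_0$ and $s\in[0,1]$:
\begin{itemize}
\item[(i)] $\dist(\nu_{sT},\mu_{P_s})\leq\ep$;
\item[(ii)] $H(p^n_{sT})\geq n(\Sigma(P_s)-\ep)$ with high probability;
\item[(iii)] if $K=0$, then $D(p^n_{sT}\|\mathsf G_{J_s})\leq\ep n$ with high probability.
\end{itemize}
If $K=0$, then also $n^{-1}\log Z_{J_s}\to\Phi_s(P_s)$, and $\nu_\sigma\to\mu_{P_s}$ under $\mathsf G_{J_s}$, both in probability.
\end{thm}

We add three remarks. {\bf 1)}~The expected number of updates is $nT$. {\bf 2)}~Assumption~\ref{ass}(i) excludes thermodynamic transitions, such as ferromagnetic ordering. It holds at all temperatures for the antiferromagnetic Potts model. {\bf 3)}~By Lemma~\ref{lem:dilute}, the inequality in Assumption~\ref{ass}(ii) only excludes the equality case.

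A suitable choice of path and penalty removes every hypothesis except non-reconstruction.

\begin{thm}[Non-reconstructible chains are locally achievable]\label{thm:fiid}
Let $P\in\Pp$ be non-reconstructible. Then $\mu_P$ is a weak limit of factors of i.i.d.

More precisely, for every $\ep>0$ there is a heat-bath dynamics, with i.i.d.\ initial spins and a deterministic schedule of finite duration, whose final law on $\TT$ is within $\ep$ of $\mu_P$ and whose final law on $\Gamma_n$ has entropy at least $n(\Sigma(P)-\ep)$ with high probability.
\end{thm}

Hard constraints and critical chains are allowed. The entropy is the largest possible, by property (G4) in Section~\ref{sec:prelim}.

\section{\textsc{Applications}}\label{sec:appli}

\subsection{Colourings and independent sets}
The $q$-state antiferromagnetic Potts model has interaction $-\beta{\bf 1}_{\{a=a'\}}$. Its chain has $P(a,a')\propto\exp(-\beta{\bf 1}_{\{a=a'\}})$. Let $\beta_r(q,d)\leq\infty$ be the supremum of the $\beta$ for which this chain is non-reconstructible.

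\begin{cor}\label{cor:potts}
Let $q\geq2$, $d\geq3$ and $0\leq\beta<\beta_r(q,d)$. Theorem~\ref{thm:anneal} applies to ordinary annealing, with $J_s=-s\beta{\bf 1}_{\{a=a'\}}$ and $K=0$.
\end{cor}

\begin{cor}\label{cor:colour}
{\rm (i)} Let $\eta>0$, let $q\geq q_0(\eta)$ and let
$$3\leq d\leq q(\log q+\log\log q+1-\log2-\eta).$$
An algorithm with expected running time $O(n)$ finds a proper $q$-colouring of $\Gamma_n$ with high probability.

{\rm (ii)} As $d\to\infty$, there are factor of i.i.d.\ independent sets of $\TT$ with density at least
$$d^{-1}\big(\log d+\log\log d-\log\log\log d-O(1)\big).$$
\end{cor}

The leading terms are reached by greedy algorithms, see \cite{AM} for colourings of sparse random graphs and \cite{LW} for independent sets. In (ii) the leading term is optimal \cite{RV}. We know of no earlier guarantee containing the second terms.

\subsection{Exact thresholds}
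Backhausz, Szegedy and Vir\'ag \cite{BSV} proved that correlations at distance $k$ in a factor of i.i.d.\ are at most $(k+1-2k/d)b^{-k/2}$ in modulus. This bound passes to weak limits. Under $\mu_P$, an eigenfunction of $\Qq$ has correlations of modulus $\rho(P)^k$. Together with Theorem~\ref{thm:fiid}, this gives the following.

\begin{cor}
Consider a family of chains in which non-reconstruction holds whenever $b\rho(P)^2\leq1$. In this family, $\mu_P$ is a weak limit of factors of i.i.d.\ if and only if $b\rho(P)^2\leq1$.
\end{cor}

This covers the Ising model \cite{BRZ} and the three- and four-state Potts models of large degree \cite{SlyPotts,MSS}. By the recent preprint \cite{OAI}, it also covers the ferromagnetic four-state Potts model in every degree.

\section{\textsc{Discussion}}\label{sec:disc}

\subsubsection*{The sense of equilibrium}
Theorem~\ref{thm:anneal} concerns local observables, and the entropy and free energy per site. It does not assert that $p^n_T$ is close to the Gibbs measure in total variation or in transport distance. Likewise, Theorem~\ref{thm:fiid} gives a limit of factors. We do not decide whether $\mu_P$ is itself a factor.

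\subsubsection*{Beyond the threshold}
No local algorithm can approach $\mu_P$ when $b\rho(P)^2>1$. If reconstruction starts before this bound, annealing is predicted to leave equilibrium already at the reconstruction threshold. We do not prove this converse.

\subsubsection*{Other graphs}
The randomness of $\Gamma_n$ enters only through properties (G1)--(G4) below. Irregular degrees and interactions between more than two spins are not treated.

\section{\textsc{Proofs}}\label{sec:proofs}

\subsection{Preliminaries}\label{sec:prelim}
A sequence of simple $d$-regular graphs, with number of vertices $n\to\infty$, is called \emph{good} if it has the following properties.
\begin{itemize}
\item[(G1)] For each $m$, all but $o(n)$ balls of radius $m$ are trees.
\item[(G2)] The adjacency matrix has norm at most $2\sqrt b+o(1)$ on the functions of zero sum.
\item[(G3)] For each $\ep>0$ there is $\delta>0$ such that, for large $n$, any $k\leq\delta n$ vertices span at most $(1+\ep)k$ edges.
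\item[(G4)] Uniformly in $P$, at most $e^{n\Sigma(P)+o(n)}$ configurations have $P_\sigma=P$. For each $r>0$ there is $c(r)>0$ such that, for large $n$ and all $P$, at most $e^{n(\Sigma(P)-c(r))}$ of them have $\dist(\nu_\sigma,\mu_P)>r$.
\end{itemize}

\begin{lem}\label{lem:good}
Every subsequence of $(\Gamma_n)$ has a further subsequence which is almost surely good.
\end{lem}

\begin{lem}\label{lem:local}
For a continuous schedule on $[0,T]$ and i.i.d.\ initial spins, $\nu_t$ is the law of a factor of i.i.d., and its finite-dimensional marginals are Lipschitz in $t$. Along a good sequence, $\nu_\sigma\to\nu_t$ in $p^n_t$-probability. Equation \eqref{eq:schedule} has a Lipschitz solution.
\end{lem}

We now fix a good sequence. Let $\Mm$ be the set of all subsequential limits of local laws of configurations on these graphs. It is compact, and it contains every $\nu_t$.

The \emph{children} of a directed edge $u\to v$ are the $b$ edges $w\to u$ with $w\neq v$. For an array $y$ indexed by directed edges, let $(By)_e$ be the sum of $y$ over the children of $e$. On a finite graph, $\langle y\rangle$ is the average over directed edges and $|y|_2=\langle|y|^2\rangle^{1/2}$. Each edge is a child of $b$ edges, so $\langle By\rangle=b\langle y\rangle$ and $|By|_2\leq b|y|_2$. The next lemma plays the role of the second moment bound over one generation in \cite{BO}.

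\begin{lem}\label{lem:NB}
There is $C=C(d)$ such that, for each $k$ and all large $n$, every array $y$ with values in a Euclidean space and $\langle y\rangle=0$ satisfies
$$|B^ky|_2\leq C(k+1)b^{k/2}|y|_2.$$
\end{lem}

Messages take values in the space $\mathcal E$ of functions on $\Ss$ modulo constants, with the norm $\|z\|=\osc z=\max z-\min z$. Define $\Lambda_J:\mathcal E\to\mathcal E$ by
$$\Lambda_J(z)(a)=\log\sum_{a'}e^{J(a,a')+z(a')}.$$
Its differential at $z$ is the stochastic matrix with rows proportional to $e^{J(a,\cdot)+z}$. Each row dominates $e^{-\osc J}$ times the probability vector proportional to $e^z$. Hence
\begin{equation}\label{eq:doeblin}
\|\Lambda_J(z)-\Lambda_J(z')\|\leq(1-e^{-\osc J})\|z-z'\|.
\end{equation}
Also $\|\Lambda_J(z)\|\leq\osc J$. The second derivatives of $\Lambda_J$ are covariances, so they are uniformly bounded.

We say that a positive $P\in\Pp$ is \emph{critical for $J$} if it is a critical point of $\Sigma+\frac d2\langle J,\cdot\rangle$ on $\Pp$. By differentiation, this means that $P(a,a')\propto e^{J(a,a')}(\pi_P(a)\pi_P(a'))^{b/d}$. Equivalently,
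\begin{equation}\label{eq:critical}
P(a,a')\propto e^{J(a,a')+bx(a)+bx(a')}\quad\text{for some $x\in\mathcal E$ with }x=\Lambda_J(bx).
\end{equation}
In this case $x=d^{-1}\log\pi_P$, and the differential of $\Lambda_J$ at $bx$ is the tagged-branch transition $\Qq$.

\subsection{Rigidity of the messages}
Let $P_*$ be critical for $J_*$, with message $x_*$, transition $\Qq$ and rate $\rho$, and assume that $b\rho^2<1$. For $z\in\mathcal E$, let $|z|$ be the standard deviation of $z$ under $\pi_{P_*}$. Then $|\Qq z|\leq\rho|z|$, and $|z|\leq\|z\|\leq C_0|z|$ for some $C_0$.

The following proposition says that an approximate solution of $x=\Lambda_J(Bx)$ which is close to $x_*$ on average is nearly constant.

\begin{prop}\label{prop:rigid}
Let $J_j\to J_*$. Let $x^j$ be uniformly bounded $\mathcal E$-valued arrays on graphs of the good sequence, of sizes $n_j\to\infty$. Assume that $|x^j-x_*|_2\to0$ and that $v_j=|x^j-\langle x^j\rangle|_2>0$. Then
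$$\liminf_{j\to\infty}\,v_j^{-1}\big|x^j-\Lambda_{J_j}(Bx^j)\big|_2>0.$$
\end{prop}

\begin{proof}
Suppose that the ratio tends to zero along a subsequence. We drop the index $j$ and note that $v\to0$.

\step{Step 1. Centring.}
Set $y=x-\langle x\rangle$ and $\Theta(z)=\Lambda_J(b\langle x\rangle+z)-\Lambda_J(b\langle x\rangle)$. Since $J\to J_*$ and $\langle x\rangle\to x_*$, we have
\begin{equation}\label{eq:taylor}
|\Theta(z)-\Qq z|\leq C|z|^2+o(1)|z|.
\end{equation}
Let $\xi=y-\Theta(By)$. This array differs from $x-\Lambda_J(Bx)$ by a constant, so $|\xi-\langle\xi\rangle|_2=o(v)$. As $\langle y\rangle=\langle By\rangle=0$, a Taylor expansion of $\Theta$ at $0$ gives $|\langle\xi\rangle|=O(v^2)$. Thus
\begin{equation}\label{eq:y}
y=\Theta(By)+\xi,\qquad|\xi|_2=o(v).
\end{equation}

\step{Step 2. The $L^2$ bound.}
By \eqref{eq:taylor} and \eqref{eq:y}, we have $y=\Qq By+\chi$ with $|\chi|_2\leq C\langle|y|^4\rangle^{1/2}+o(v)$. The operators $\Qq$ and $B$ commute, so $k$ iterations give
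$$v\leq\rho^k|B^ky|_2+kb^k|\chi|_2.$$
Since $\rho\sqrt b<1$, Lemma~\ref{lem:NB} lets us fix $k$ such that the first term is eventually at most $v/2$. Hence there is $C_1$ such that, for large $j$,
\begin{equation}\label{eq:fourth}
v^2\leq C_1\langle|y|^4\rangle.
\end{equation}
In the remaining steps we show that $\langle|y|^4\rangle=o(v^2)$.

\step{Step 3. Combining the two contractions.}
Choose $\rho'>\rho$ with $b\rho'^2<1$. By \eqref{eq:taylor}, there is $\zeta>0$ such that $|\Theta(z)|\leq\rho'|z|$ whenever $|z|\leq bC_0\zeta$ and $j$ is large. By \eqref{eq:doeblin}, $\Theta$ is $\kappa$-Lipschitz for $\|\cdot\|$, for some fixed $\kappa<1$. Set $\theta=\max(b\rho'^2,\kappa)<1$ and introduce the infimal convolution
$$g(z)=\min_{z=z'+z''}\big(|z'|^2+\zeta\|z''\|\big).$$
It satisfies
\begin{equation}\label{eq:g}
\min\big(|z|^2/4,\,\zeta|z|/2\big)\leq g(z)\leq|z|^2.
\end{equation}
Comparing an optimal decomposition with $z=0+z$ gives $|z'|^2\leq\zeta\|z'\|$, and so $|z'|\leq C_0\zeta$.

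Take optimal decompositions $y_f=y_f'+y_f''$ for the children $f$ of an edge $e$. Then
$$
\Big|\Theta\Big(\sum_fy_f'\Big)\Big|^2\leq b\rho'^2\sum_f|y_f'|^2,\qquad
\Big\|\Theta\Big(\sum_fy_f\Big)-\Theta\Big(\sum_fy_f'\Big)\Big\|\leq\kappa\sum_f\|y_f''\|.
$$
Put $g_e=g(y_e)$ and $\omega_e=\zeta\|\xi_e\|$. By \eqref{eq:y},
\begin{equation}\label{eq:sub}
g_e\leq\theta\sum_{f\text{ child of }e}g_f+\omega_e.
\end{equation}
Set $N=dnv^2$, so that $N=o(n)$. We have $\sum_eg_e\leq N$ and $\sum_e\omega_e^2=o(N)$. Also $g_e\leq L$ for a constant $L$.

\step{Step 4. The $L^1$ bound on a sparse subgraph.}
Fix $\eta>0$. Choose an integer $m$ and $\tau_0>0$ with
\begin{equation}\label{eq:choice}
\theta^mL+b\tau_0/(1-\theta)\leq\eta.
\end{equation}
Then fix $\ell>0$. Since $\int_0^\infty\#\{e:g_e>\tau\}\,d\tau\leq N$, there is $\tau\in[\tau_0\exp(-\ell),\tau_0]$, depending on $j$, such that
$$\tau\,\#\{e:g_e>\tau\}\leq N/\ell.$$
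Let $\Gamma'$ be the subgraph formed by the edges which have $g_e>\tau$ in at least one direction. It has at most $N/(\tau\ell)=O(N)=o(n)$ edges. By (G3), each of its components with $k$ vertices has at most $(1+o(1))k$ edges, uniformly over the components. We can therefore delete $o(N)$ edges, called \emph{exceptional}, so that each component has at most one cycle. Orient the remaining edges so that each vertex has at most one outgoing edge, and let $U$ be the resulting set of directed edges.

Let $f=(w\to u)$ be a child of some $e=(u\to v)$ in $U$. If its edge is not in $\Gamma'$, then $g_f\leq\tau$. If its edge is in $\Gamma'$ and is not exceptional, then $f\in U$, because $e$ is the only edge of $U$ leaving $u$. For the same reason, $f$ is a child of no other edge of $U$. Summing \eqref{eq:sub} over $U$ thus gives
$$\sum_{e\in U}g_e\leq\theta\sum_{e\in U}g_e+b\tau\,\#U+o(N)+\sum_{e\in U}\omega_e.$$
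The last sum is $o(N)$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{eq:U}
\sum_{e\in U}g_e\leq\frac{bN}{(1-\theta)\ell}+o(N).
\end{equation}

\step{Step 5. Following one branch.}
Call a vertex \emph{bad} if it is the head of some $f\in U$ with $g_f>\tau_0$, or an endpoint of an exceptional edge, or the tail of some $e$ with $\omega_e>\tau_0$. By \eqref{eq:U}, the number of bad vertices is at most $bN/((1-\theta)\tau_0\ell)+o(N)$.

Suppose that $u$ is not bad. An edge $f$ entering $u$ with $g_f>\tau_0$ must then be the reversal of the edge of $U$ leaving $u$. There is at most one such $f$. So, for every $e$ with tail $u$, \eqref{eq:sub} yields
$$g_e\leq\theta\max_{f\text{ child of }e}g_f+b\tau_0.$$
If no bad vertex lies within distance $m$ of the tail of $e$, we iterate this $m$ times along the branch of maximising children. By \eqref{eq:choice}, we get $g_e\leq\eta$. Consequently,
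$$\limsup_{j\to\infty}\frac{\#\{e:g_e>\eta\}}N\leq\frac{d^{m+2}\,b}{(1-\theta)\tau_0\ell}.$$
Since $m$ and $\tau_0$ do not depend on $\ell$, the left-hand side is zero.

By \eqref{eq:g}, for each $\alpha>0$ the proportion of edges with $|y_e|>\alpha$ is therefore $o(v^2)$. As $y$ is bounded, $\langle|y|^4\rangle\leq(\alpha^2+o(1))v^2$. This contradicts \eqref{eq:fourth} when $\alpha^2<1/C_1$.
\end{proof}

\subsection{Absence of nearby metastable states}
The next proposition is where non-reconstruction is used.

\begin{prop}\label{prop:isol}
Let $P_*$ be critical for $J_*$ and non-reconstructible, with $b\rho(P_*)^2<1$. Let $J_j\to J_*$, and let $\nu^j\in\Mm$ be Gibbs measures on $\TT$ for $J_j$ such that $\nu^j\to\mu_{P_*}$. Then $P_{\nu^j}$ is critical for $J_j$ for all large $j$.
\end{prop}

\begin{proof}
{\it Step 1. Messages of a Gibbs measure.}
Given $J$ and a configuration $\sigma$, on $\TT$ or on a finite graph, define
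$$x^{(0)}_{u\to v}=J(\cdot,\sigma_u),\qquad x^{(m+1)}=\Lambda_J(Bx^{(m)}).$$
These arrays are bounded by $\osc J$, and their construction commutes with covering maps. Under a Gibbs measure for $J$ on $\TT$, the conditional law of $(\sigma_u,\sigma_v)$ given the spins at distance more than $m$ from the edge $\{u,v\}$ is
$$
\Pi_m(a,a')\propto\exp\big(J(a,a')+(Bx^{(m)})_{u\to v}(a)+(Bx^{(m)})_{v\to u}(a')\big).
$$
This is a backward martingale, and it converges almost surely to some $\Pi_\infty$. Its entries are bounded away from zero, and $x^{(m+1)}_{u\to v}$ is a continuous function of $(J,\Pi_m)$. Hence $x^{(m)}$ converges almost surely to an invariant array $x^{(\infty)}$, which satisfies $x^{(\infty)}=\Lambda_J(Bx^{(\infty)})$.

\step{Step 2. The messages are close to $x_*$.}
First take $J=J_*$ and the measure $\mu_{P_*}$. By \eqref{eq:critical}, $\Qq(a,a')$ is a constant multiple of $\exp(J_*(a,a')+bx_*(a')-x_*(a))$. By induction on $m$, the conditional law of $\sigma_v$, given the spins at distance $m+1$ from $v$ in the branch of $u$, is proportional to $\pi_{P_*}\exp(x^{(m)}_{u\to v}-x_*)$. By non-reconstruction and Jensen's inequality, this law tends to $\pi_{P_*}$. So $x^{(m)}_e\to x_*$ and $\Pi_m\to P_*$ in probability.

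Now take $J=J_j$ and the measure $\nu^j$. For every $m$, Jensen's inequality gives
$$\EE_{\nu^j}\|\Pi_\infty-P_*\|_1\leq\EE_{\nu^j}\|\Pi_m-P_*\|_1.$$
The right-hand side involves finitely many spins and is continuous in the interaction. Letting $j\to\infty$ and then $m\to\infty$, we see that the left-hand side tends to zero. Therefore $\EE_{\nu^j}|x^{(\infty)}_e-x_*|^2\to0$.

\step{Step 3. The messages are deterministic.}
Suppose that $x^{(\infty)}_e$ has standard deviation $w_j>0$ under $\nu^j$ for infinitely many $j$. For each such $j$, choose $m$ large. Then, using $\nu^j\in\Mm$, choose a configuration on a graph of size $n_j\geq j$ whose local law is very close to $\nu^j$. Let $x^j$ be the array $x^{(m)}$ of this configuration. By Steps 1 and 2, the choices can be made so that
$$
|x^j-x_*|_2\to0,\qquad|x^j-\langle x^j\rangle|_2\geq w_j/2,\qquad|x^j-\Lambda_{J_j}(Bx^j)|_2\leq w_j/j.
$$
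This contradicts Proposition~\ref{prop:rigid}. For large $j$, the array $x^{(\infty)}$ is thus equal to a deterministic constant $x$ with $x=\Lambda_{J_j}(bx)$. Then $P_{\nu^j}=\EE_{\nu^j}[\Pi_\infty]=\Pi_\infty$ has the form \eqref{eq:critical}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:anneal}}
Step 1 is Holley's free energy argument \cite{Holley}, which Shriver \cite{Shriver1} extended to non-amenable graphs through finite approximations; see also \cite{LMRRW}.

Let $R^J_v$ be the heat-bath kernel at $v$. For an invariant measure $\nu$, set
$$\Delta(s,\nu)=\sup_\varphi\,\nu\big(\varphi-R_o^{J[s,\pi_\nu]}\varphi\big)\in[0,2],$$
where the supremum runs over functions of finitely many spins with $|\varphi|\leq1$. The function $\Delta$ is lower semicontinuous. If it vanishes, then $\nu$ has the single-site conditional laws of $J[s,\pi_\nu]$. These are positive, so $\nu$ is a Gibbs measure for this interaction \cite[Theorem~1.33]{Georgii}.

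For the annealing of duration $T$, define
$$
F(t)=\int_0^t\Big(\frac d{2T}\big\langle J'_{\tau/T},P_{\tau/T}-P_{\nu_\tau}\big\rangle-\Delta(\tau/T,\nu_\tau)^2\Big)\,d\tau.
$$
This Lipschitz function depends only on the dynamics on $\TT$. Throughout, $s=t/T$. Note that $s\mapsto P_s$ is continuous, by uniqueness of the maximiser.

\step{Step 1. Entropy balance.}
Write $p=p^n_t$ and $R_v=R_v^{\widehat J(t)}$, and let $\bar P^n_t$ be the mean of $P_\sigma$ under $p$. The law $p$ is positive and $\dot p=\sum_v(pR_v-p)$. The ratio $pR_v/\mathsf G_{\widehat J(t)}$ does not depend on $\sigma_v$. Hence, by Pinsker's inequality,
\begin{align*}
\partial_tH(p)+\tfrac{dn}2\big\langle\widehat J(t),\partial_t\bar P^n_t\big\rangle
&=\sum_v\big(D(p\|pR_v)+D(pR_v\|p)\big)\\
&\geq\sum_v\|p-pR_v\|_1^2.
\end{align*}
Test $p-pR_v$ against a copy of $\varphi$ centred at $v$. By (G1), Lemma~\ref{lem:local} and Jensen's inequality,
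$$\liminf_n\,n^{-1}\sum_v\|p-pR_v\|_1^2\geq\Delta(s,\nu_t)^2.$$
We integrate in time and let $n\to\infty$. We use Fatou's lemma for this term. For the energy term, we integrate by parts and use $\bar P^n_\tau\to P_{\nu_\tau}$. With $h(t)=\liminf_nn^{-1}H(p^n_t)$, we obtain
$$
h(t)\geq H(\pi_0)+\int_0^t\Delta(\tau/T,\nu_\tau)^2\,d\tau-\frac d2\int_0^t\big\langle\widehat J(\tau),\partial_\tau P_{\nu_\tau}\big\rangle\,d\tau.
$$
By \eqref{eq:schedule}, for almost every $t$,
$$
\tfrac d2\big\langle\widehat J(t),\partial_tP_{\nu_t}\big\rangle=\partial_t\big(\Phi_{t/T}(P_{\nu_t})-\Sigma(P_{\nu_t})\big)-\tfrac d{2T}\langle J'_s,P_{\nu_t}\rangle.
$$
Moreover $\Sigma(P_0)=H(\pi_0)$, and the maximum $s\mapsto\Phi_s(P_s)$ has derivative $\frac d2\langle J_s',P_s\rangle$. Combining these identities gives
\begin{equation}\label{eq:balance}
\big(\Phi_s(P_s)-\Phi_s(P_{\nu_t})\big)+\big(\Sigma(P_{\nu_t})-h(t)\big)\leq F(t).
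\end{equation}

\step{Step 2. If $F$ is small, the law is near equilibrium.}
By Lemma~\ref{lem:local}, $p^n_t$ gives mass $1-o(1)$ to configurations whose local law is within $o(1)$ of $\nu_t$. There are polynomially many values of $P_\sigma$, and $\Sigma(P)$ and $\mu_P$ are continuous in $P$. So (G4) gives, for each $r>0$,
$$h(t)\leq\Sigma(P_{\nu_t})-c(r/2)\,{\bf 1}\{\dist(\nu_t,\mu_{P_{\nu_t}})>r/2\}.$$
In particular, both brackets in \eqref{eq:balance} are nonnegative. By compactness, $\Phi_s(P_s)-\Phi_s(P)$ is bounded away from zero on the set of $(s,P)$ with $\dist(\mu_P,\mu_{P_s})\geq r/2$. Hence there is $\delta(r)>0$, independent of $t$ and $T$, such that
\begin{equation}\label{eq:near}
F(t)\leq\delta(r)\quad\Longrightarrow\quad\dist(\nu_t,\mu_{P_s})\leq r.
\end{equation}

\step{Step 3. Near equilibrium, any lag dissipates.}
We claim that there is $r_0>0$ such that, for all $s\in[0,1]$ and $\nu\in\Mm$,
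$$\dist(\nu,\mu_{P_s})\leq r_0\ \text{ and }\ \Delta(s,\nu)=0\quad\Longrightarrow\quad P_\nu=P_s.$$
Otherwise there are $s_j\to s$ and $\nu^j\to\mu_{P_s}$ in $\Mm$ such that $\nu^j$ is Gibbs for $J[s_j,\pi_{\nu^j}]$ and $P_{\nu^j}\neq P_{s_j}$. A positive $P$ is a critical point of $\Phi_s$ exactly when it is critical for $J[s,\pi_P]$. Proposition~\ref{prop:isol} therefore applies with $P_*=P_s$. It shows that $P_{\nu^j}$ is a critical point of $\Phi_{s_j}$ for large $j$.

The Hessian of $\Phi_{s_j}$ does not depend on $j$, and it is negative definite on a convex neighbourhood of $P_s$. This neighbourhood eventually contains the two critical points $P_{\nu^j}$ and $P_{s_j}$, which must then be equal. This proves the claim.

Fix $\ep'>0$. Consider the pairs $(s,\nu)\in[0,1]\times\Mm$ with $\dist(\nu,\mu_{P_s})\leq r_0$ and $\|P_\nu-P_s\|_1\geq\ep'$. They form a compact set on which $\Delta^2$ is positive and lower semicontinuous, hence at least some $\gamma>0$. Thus
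\begin{equation}\label{eq:lag}
\|P_\nu-P_s\|_1\leq\ep'+\tfrac2\gamma\Delta(s,\nu)^2\quad\text{if }\nu\in\Mm\text{ and }\dist(\nu,\mu_{P_s})\leq r_0.
\end{equation}

\step{Step 4. Conclusion.}
Let $C_2=\frac d2\max_{s,a,a'}|J'_s(a,a')|$. Take $\ep'$ with $C_2\ep'<\delta(r_0)$, and then $T\geq2C_2/\gamma$. By \eqref{eq:near} and \eqref{eq:lag}, for almost every $t$ with $F(t)\leq\delta(r_0)$,
$$F'(t)\leq\frac{C_2}T\Big(\ep'+\frac2\gamma\Delta(s,\nu_t)^2\Big)-\Delta(s,\nu_t)^2\leq\frac{C_2\ep'}T.$$
Since $F(0)=0$, the function $F$ never reaches $\delta(r_0)$, and $F\leq C_2\ep'$ on $[0,T]$. For small $\ep'$, \eqref{eq:near} gives (i), and \eqref{eq:balance} gives $h(t)>\Sigma(P_s)-\ep$.

Now let $K=0$. By (G4), $\log Z_{J_s}\leq n\Phi_s(P_s)+o(n)$. Hence, by \eqref{eq:balance},
$$0\leq D(p^n_t\|\mathsf G_{J_s})=\log Z_{J_s}-H(p^n_t)-\tfrac{dn}2\langle J_s,\bar P^n_t\rangle\leq nF(t)+o(n).$$
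This is the bound in (iii). The first inequality and \eqref{eq:balance} also give $\log Z_{J_s}\geq n(\Phi_s(P_s)-F(t))-o(n)$. Letting $\ep'\to0$, we get $n^{-1}\log Z_{J_s}\to\Phi_s(P_s)$. By the count in Step 2, the configurations with $\dist(\nu_\sigma,\mu_{P_s})>r$ have total weight at most $e^{n(\Phi_s(P_s)-\delta(r))+o(n)}$. Their Gibbs probability thus tends to zero.

Finally, $F$ does not depend on the graphs, and \eqref{eq:balance} holds along every good sequence. The same $T_0$ therefore serves for all good sequences, and Lemma~\ref{lem:good} gives the statements for $\Gamma_n$.\qed

\subsection{Proof of Theorem~\ref{thm:fiid}}
Remove the spins of zero probability and write $\pi=\pi_P$. Fix $s_1<1$ and set
\begin{align*}
P_s&=ss_1P+(1-ss_1)\pi\otimes\pi,\\
J_s(a,a')&=\log P_s(a,a')-\tfrac bd\log\big(\pi(a)\pi(a')\big).
\end{align*}
Each $P_s$ is positive, and satisfies Assumption~\ref{ass}(ii) by Lemma~\ref{lem:dilute}. For $P'\in\Pp$,
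\begin{equation}\label{eq:KL}
\Sigma(P')+\tfrac d2\langle J_s,P'\rangle=-\tfrac d2D(P'\|P_s)+bD(\pi_{P'}\|\pi).
\end{equation}
Take $\pi^\circ=\pi$ and $K=2b/\min\pi$. Since $D(\pi'\|\pi)\leq\sum_a(\pi'(a)-\pi(a))^2/\pi(a)$, we get $\Phi_s(P')\leq-\frac d2D(P'\|P_s)$, with equality at $P_s$. This proves Assumption~\ref{ass}(i).

Apply Theorem~\ref{thm:anneal} with $s=1$ and let $s_1\to1$. We conclude by the continuity of $\mu_P$ and $\Sigma(P)$ in $P$, and by Lemma~\ref{lem:local}.\qed

\subsection{Proofs of Corollaries~\ref{cor:potts} and~\ref{cor:colour}}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
Let $P_s\propto e^{J_s}$, and let $\pi$ be its uniform marginal. Choose $\beta'>\beta$ whose chain $P^{\beta'}$ is non-reconstructible. Each $P_s$ equals $s'P^{\beta'}+(1-s')\pi\otimes\pi$ for some $s'\in[0,1)$. Lemma~\ref{lem:dilute} then gives Assumption~\ref{ass}(ii).

For $P'\in\Pp$, put $\phi=\pi_{P'}/\pi$. The nontrivial eigenvalue of the tagged-branch chain is nonpositive, so $\langle\phi\otimes\phi,P_s\rangle\leq1$. The variational formula for relative entropy yields
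$$D(P'\|P_s)\geq\langle\log(\phi\otimes\phi),P'\rangle-\log\langle\phi\otimes\phi,P_s\rangle\geq2D(\pi_{P'}\|\pi).$$
Identity \eqref{eq:KL} holds up to an additive constant. Hence $\Phi_s(P')\leq\Phi_s(P_s)-\frac12D(P'\|P_s)$, which gives Assumption~\ref{ass}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:colour}]
(i) Sly \cite{SlyCol} proved that proper $k$-colourings of the $b$-ary tree are non-reconstructible for $b\leq k(\log k+\log\log k+1-\log2-o(1))$. This applies with $k=q-3$. By Lemma~\ref{lem:dilute}, $\beta_r(q-3,d)=\infty$.

Let $\delta$ be such that (G3) holds for $\Gamma_n$ with high probability when $\ep=1/4$. Anneal with $q-3$ colours, with $\beta$ and $T$ large. With high probability, at most $\delta n$ vertices then belong to a monochromatic edge. Every subgraph on these vertices has a vertex of degree at most two. They can therefore be properly recoloured with the three remaining colours, in linear time.

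(ii) Bhatnagar, Sly and Tetali \cite{BST} proved that the hard-core chain is non-reconstructible up to fugacity $\lambda=(\log2-o(1))\log^2b/(2\log\log b)$. Its density $\alpha$ solves $\lambda=\alpha(1-\alpha)^b(1-2\alpha)^{-d}$. At this fugacity,
$$d\alpha=\log d+\log\log d-\log\log\log d+O(1).$$
Take a factor of i.i.d.\ close to this chain, given by Theorem~\ref{thm:fiid}. Delete every occupied vertex which has an occupied neighbour. The loss of density is arbitrarily small.
\end{proof}

\section{\textsc{Appendix}}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:dilute}}
Suppose that $b\rho^2>1$. Let $\phi$ be a centred eigenfunction of $\Qq$ of unit variance, with eigenvalue $\lambda=\pm\rho$. Set
$$W_m=|\GG_m|^{-1}\lambda^{-m}\sum_{u\in\GG_m}\phi(X_u).$$
The many-to-one formula gives $\EE[W_m\phi(X_o)]=1$. At most $b^l$ vertices of $\GG_m$ lie at distance $2l$ from a given one, and $|\GG_m|\geq b^m$. Sorting pairs by their most recent common ancestor, we get $\EE[W_m^2]\leq\sum_{l=0}^m(b\rho^2)^{l-m}$, which is bounded. By the Cauchy--Schwarz inequality, $\EE[\phi(X_o)\mid X_u,u\in\GG_m]$ does not tend to zero. So $P$ is reconstructible.

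The diluted chain is obtained by keeping each edge with probability $s$, and running independent copies of the original chain on the clusters. Given the percolation, only the spins of $\GG_m$ in the cluster of $o$ carry information about $X_o$. Non-reconstruction follows from Jensen's inequality. On centred functions, the diluted transition is $s\Qq$.

\subsection{Proof of Lemma~\ref{lem:good}}
By a diagonal argument and the Borel--Cantelli lemma, it suffices to check each property with high probability, for fixed values of its parameters. Property (G1) holds because the expected number of cycles of each length is bounded. Property (G2) is Friedman's theorem \cite{Friedman}. Property (G3) is the edge expansion of small sets \cite[Theorem~4.16]{HLW}.

Property (G4) is a standard first moment count, see also \cite{BBS}. We may use the configuration model, which is simple with probability bounded away from zero. Write $\pi=\pi_P$ and $m_{aa'}=dnP(a,a')$. The expected number of $\sigma$ with $P_\sigma=P$ is
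$$
\frac{n!}{\prod_a(n\pi(a))!}\cdot\frac{\prod_a(dn\pi(a))!}{\prod_{a,a'}m_{aa'}!}\cdot\frac{\prod_{a<a'}m_{aa'}!\,\prod_a(m_{aa}-1)!!}{(dn-1)!!}=e^{n\Sigma(P)+O(\log n)}.
$$

Fix $\sigma$ and condition on $P_\sigma=P$. The matching is then the image of a fixed one under independent uniform permutations of the half-edges of each spin. Let $\varphi$ be a function of finitely many spins. Exploring the neighbourhood of a uniform vertex shows that $\EE[\nu_\sigma(\varphi)]-\mu_P(\varphi)\to0$ along any convergent sequence of $P$, hence uniformly in $P$. A transposition changes at most two edges, and so changes $\nu_\sigma(\varphi)$ by $O(1/n)$. By Azuma's inequality, a fixed deviation has exponentially small probability, uniformly in $P$. The event $\dist(\nu_\sigma,\mu_P)>r$ implies such a deviation for one of finitely many $\varphi$. Markov's inequality and a union bound over the polynomially many $P$ give (G4).

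\subsection{Proof of Lemma~\ref{lem:local}}
Give each vertex its initial spin and a Poisson clock with independent uniform marks. Perform each update by applying the quantile function of the conditional law to the mark. The spin at $(v,t)$ is computed by tracing the updates backwards. This reaches distance $m$ from $v$ only if the clocks along some self-avoiding path of $m$ vertices ring in a prescribed order. That event has probability at most $(dT)^m/m!$.

On $\TT$, the spin is therefore an equivariant function of almost surely finitely many labels, and its law depends continuously on the schedule. On a finite graph, the same bound shows that distant vertices are asymptotically independent. With (G1) and Chebyshev's inequality, this gives $\nu_\sigma\to\nu_t$. A vertex is updated in $[t,t']$ with probability at most $t'-t$, which gives the Lipschitz property.

Consider the paths $(\pi(t))_{t\leq T}$ of probability vectors which are $2$-Lipschitz for $\|\cdot\|_1$. They form a compact convex set. Send such a path to $(\pi_{\nu_t})_{t\leq T}$, computed with the schedule $J[t/T,\pi(t)]$. This is a continuous map of the set into itself. Schauder's theorem provides a fixed point, which solves \eqref{eq:schedule}.

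\subsection{Proof of Lemma~\ref{lem:NB}}
We may assume that $y$ is real-valued, and we use unnormalised Euclidean norms. Let $A$ be the adjacency matrix. Put $y^k=B^ky$ and $Y^k(v)=\sum_{u\sim v}y^k_{u\to v}$. Then
\begin{equation}\label{eq:NB}
y^{k+1}_{u\to v}=Y^k(u)-y^k_{v\to u}.
\end{equation}
Summing over $v$ gives $\sum_vy^{k+1}_{u\to v}=bY^k(u)$. Summing over $u$ then gives $Y^{k+1}=AY^k-bY^{k-1}$ for $k\geq1$. Let $U_k$ be the Chebyshev polynomials of the second kind. For $k\geq2$,
$$Y^k=b^{(k-1)/2}U_{k-1}\Big(\frac A{2\sqrt b}\Big)Y^1-b^{k/2}U_{k-2}\Big(\frac A{2\sqrt b}\Big)Y^0.$$
The functions $Y^0$ and $Y^1$ have zero sum, and $|U_k|\leq k+1$ on $[-1,1]$. By (G2), for fixed $k$ and large $n$, $\|Y^k\|_2\leq C(d)(k+1)b^{k/2}\|y\|_2$. By \eqref{eq:NB}, $\|y^{k+1}\|_2\leq\sqrt d\,\|Y^k\|_2+\|y^k\|_2$, and the result follows by summation.

\end{document}
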